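# Dimension of stationary measures associated to an irreducible analytic IFS on $\mathbb R^d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Phi$ be an iterated function system of real analytic contractions in $\mathbb R^d$, and let $\mu$ be the stationary measure given by a positive probability vector. Assume that $\Phi$ is irreducible, in a sense that excludes invariant analytic subsets and distributions, and that the weakest contraction rate is a simple Lyapunov exponent. We prove that $\dim\mu$ is given by the Kaplan–Yorke formula evaluated at the Furstenberg entropy. If $\Phi$ is exponentially separated, the Furstenberg entropy can be replaced by the random walk entropy. The maps may be nonlinear and non-conformal, their images may overlap, and $d$ is arbitrary. For dominated systems we also compute the dimension of the attractor.

## 1. Introduction and the main result

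### 1.1. Background

Let $X\subset\mathbb R^d$ be compact and convex with nonempty interior. An *analytic IFS* on $X$ is a finite family $\Phi=\{\varphi_i\}_{i\in\Lambda}$ of injective maps $X\to X$, real analytic near $X$, with $\det D\varphi_i\ne0$ and $\|D\varphi_i\|<1$ on $X$. For a word $u=i_1\dots i_n$ put $\varphi_u=\varphi_{i_1}\circ\dots\circ\varphi_{i_n}$. Let $K$ be the attractor and $\Pi:\Lambda^{\mathbb N}\to K$ the coding map.

Fix a positive probability vector $p$, and let $\omega$ have law $p^{\mathbb N}$. The law $\mu$ of $\Pi\omega$ is the unique probability measure with $\mu=\sum p_i\,\varphi_i\mu$. Write $\alpha_1\ge\dots\ge\alpha_d$ for singular values. The Lyapunov exponents $0<\chi_1\le\dots\le\chi_d$ are the almost sure limits
$$\chi_j=-\lim_n\tfrac1n\log\alpha_j\big(D\varphi_{\omega|_n}(\Pi\sigma^n\omega)\big).$$
The Furstenberg entropy and the random walk entropy are
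$$h_F=H(p)-H(\omega_0\mid\Pi\omega),\qquad h_{RW}=\lim_n\tfrac1nH(\varphi_{\omega|_n}).$$
We have $h_F\le h_{RW}\le H(p)$. Also $h_{RW}=H(p)$ when there are no exact overlaps, that is, when distinct words give distinct maps. For $h\ge0$ set
$$\dim_L(h)=\min\Big\{d,\ \min_{0\le j<d}\Big(j+\frac{h-\chi_1-\dots-\chi_j}{\chi_{j+1}}\Big)\Big\}=\int_0^{1/\chi_1}\min\Big\{h,\sum_{\chi_i\le1/s}\chi_i\Big\}\,ds.\tag{1.1}$$
The Lyapunov dimension $\dim_L(H(p))$ is always an upper bound for $\dim\mu$ [FS]. A central problem is to find explicit conditions for equality.

For similarities of the line, Hochman [Ho] proved equality under exponential separation, and this hypothesis has recently been weakened to the absence of exact overlaps [KK, O]. For affine maps, under irreducibility and non-conformality assumptions, equality was proved in the plane by Bárány, Hochman and Rapaport [BHR] under the strong open set condition, and by Hochman and Rapaport [HR] under exponential separation. Rapaport [R1] treated $d=3$ under the strong open set condition. Li, Pan and Zhang [LPZ] then proved $\dim\mu=\dim_L(h_F)$ for affine systems with Zariski dense linear parts in every dimension. They point out that their method does not evaluate $h_F$ when there are overlaps.

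Less is known for nonlinear maps. Rapaport [R2] extended Hochman's theorem to analytic systems on the line, and suggested that other results of the theory should have analytic versions. Feng and Rapaport [FR] treated holomorphic systems in $\mathbb C$. Li, Pan, Tong and Xu [LPTX] treated surface repellers and the corresponding uniformly non-conformal planar systems, in finite smoothness. Exact dimensionality in general is due to Brown and Rodriguez Hertz [BR].

### 1.2. The main result

**Definition 1.1.** $\Phi$ is *exponentially separated* if there is $c>0$ such that, for infinitely many $n$, we have $\sup_X|\varphi_u-\varphi_v|\ge c^n$ whenever $u,v\in\Lambda^n$ and $\varphi_u\ne\varphi_v$.

**Definition 1.2.** $\Phi$ is *irreducible* if, for every nonzero real analytic $1$-form $\eta$ on $X$ and every $x\in K$, the covectors $(\varphi_u^*\eta)_x$, $u\in\Lambda^*$, span $T_x^*\mathbb R^d$.

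If these forms have generic rank less than $d$, their common kernel is an invariant analytic distribution, possibly with singularities. If they have generic rank $d$ but degenerate at a point of $K$, their degeneracy locus is forward invariant and so contains $K$. Thus $\Phi$ is irreducible whenever it preserves no such distribution and $K$ lies in no proper analytic subset.

**Theorem 1.3.** *Let $\Phi$ be an irreducible analytic IFS on $X\subset\mathbb R^d$, and let $p$ be a positive probability vector. If $d\ge2$, suppose that $\chi_1<\chi_2$. Then $\mu$ is exact dimensional and*
$$\dim\mu=\dim_L(h_F).$$
*If moreover $\Phi$ is exponentially separated, then*
$$\dim\mu=\dim_L(h_{RW}).$$
*In particular, $\dim\mu$ equals the Lyapunov dimension when $\Phi$ is exponentially separated and has no exact overlaps.*

For $d=1$, irreducibility means that the maps have no common fixed point, so we recover the theorem of [R2]. By Proposition 1.5, Theorem 1.3 also contains the dimension formulas for measures quoted above from [BHR, HR, R1], and that of [LPZ] apart from the trivial case of a common fixed point. Its second assertion goes beyond those papers already for affine maps when $d\ge3$. The exponents $\chi_2,\dots,\chi_d$ may have multiplicities or resonances, and no domination or bunching is assumed.

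The theorem does not cover the case $\chi_1=\chi_2$, which includes the setting of [FR]. We also do not remove exponential separation from the second assertion.

### 1.3. Dimension of attractors

Let $\phi^s$ be Falconer's singular value function. The singularity dimension $s(\Phi)$ is the zero of
$$s\mapsto\lim_n\tfrac1n\log\sum_{u\in\Lambda^n}\sup_{x\in K}\phi^s(D\varphi_u(x)).$$
Call $\Phi$ *dominated* if for each $1\le j<d$ there is a closed convex cone in $\wedge^j\mathbb R^d$, containing no line and with nonempty interior, whose nonzero vectors are mapped into its interior, up to sign, by every $\wedge^jD\varphi_i(x)$.

**Corollary 1.4.** *Suppose that $\Phi$ is dominated, exponentially separated and without exact overlaps, and that each iterate $\Phi^n=\{\varphi_u\}_{u\in\Lambda^n}$ is irreducible. Then $\dim_HK=\dim_BK=\min\{d,s(\Phi)\}$.*

*Proof.* The upper box dimension of $K$ is at most $s=s(\Phi)$, by [FS, Theorem 1.1]. The cone conditions have the following standard consequences. Up to uniform constants, $\phi^s(D\varphi_u(x))$ is a quantity $\phi^s(u)$ that is independent of $x$ and multiplicative in $u$. Also $\chi_1<\chi_2$ for all weights on all iterates.

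Hence $\sum_{|u|=n}\phi^s(u)\asymp1$. Give $\Phi^n$ weights proportional to $\phi^s(u)$. Their entropy then differs by $O(1)$ from the asymptotic decay rate of $\phi^s$ along the associated random products. All exponents of $\Phi^n$ are at least a constant times $n$, so the Lyapunov dimensions tend to $\min\{d,s\}$. Each $\Phi^n$ is exponentially separated, as one sees by appending a common suffix to two words. Now apply Theorem 1.3. ∎

### 1.4. Verifying the hypotheses

The criterion in part (3) below adapts the dual system of Bárány, Kolossváry and Troscheit [BKT].

**Proposition 1.5.**

1. *An affine IFS is irreducible if it has no common fixed point and its linear parts have no common nontrivial proper invariant subspace.*
2. *Suppose that $\varphi_1$ is a diagonal linear map with multiplicatively independent positive entries, and that $\varphi_2(0)$ and $D\varphi_2(0)$ have no zero entries. Then all iterates of $\Phi$ are irreducible.*
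3. *Put $J_u=\nabla\log|\det D\varphi_u|$ and $r=\max_i\sup_X\|D\varphi_i\|$. Suppose that $|J_i-J_j|>\frac{2r}{1-r}\max_k\sup_X|J_k|$ on $X$ for all letters $i\ne j$. Then $\Phi$ is exponentially separated and has no exact overlaps.*

*Proof.* For (1) and (2), let $\mathcal W$ be the closed span of the pullbacks of $\eta$, in a Hilbert space of holomorphic forms near $X$. It is preserved by the spectral projections of the compact operator given by pullback under a word.

(1) These projections show that $\mathcal W$ contains a nonzero polynomial form. The Zariski closure of the semigroup contains all translations, since otherwise it would be reductive and have a fixed point. So $\mathcal W$ contains a nonzero constant form, and hence all constant forms.

(2) Use only words of length divisible by $n$. The eigenforms of $(\varphi_1^n)^*$ are monomials times combinations of the forms $\theta_k=dx_k/x_k$. So, off the coordinate hyperplanes, $\mathcal W$ spans a fixed nonzero space $Z$ of such combinations. Let $\sum a_i\theta_i\in Z$. Pull it back by $\varphi_1^{n-1}\varphi_2$ and differentiate the coefficients at $0$. This gives
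$$\Big(\sum_ia_i\,\partial_k\varphi_{2,i}(0)/\varphi_{2,i}(0)\Big)\theta_k\in Z\quad\text{for every }k.$$
Hence $Z$ contains some $\theta_k$, and then all of them. Finally, $\varphi_2\varphi_1^{jn-1}$ moves every point off the hyperplanes when $j$ is large.

(3) We have $J_{ui}=J_i+D\varphi_i^{T}\,(J_u\circ\varphi_i)$. So $|J_u-J_v|$ is bounded below for words ending in different letters, and $|J_u-J_v|\ge c^n$ for all distinct $u,v\in\Lambda^n$. The maps $\varphi_u$ are bounded in $C^3$, so interpolation gives an exponential lower bound in the supremum norm. ∎

For example, on the unit ball take $\varphi_i(x)=A_ix+b_i+t\langle v_i,x\rangle x$ with distinct vectors $v_i$ and $v_1=b_1=0$. Let $A_1$ be a small diagonal matrix as in (2), let the other $A_i$ be close to it, and let $t>0$ be small. If $A_2$ and $b_2$ have no zero entries, Corollary 1.4 applies, however the translations make the pieces overlap.

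### 1.5. About the proof and structure of the paper

As in [R2], the first step is a reduction to finite dimensions. We obtain it from the Oseledets theorem for the operators $f\mapsto f\circ\varphi_i$. A coded point, together with the shape of the small cylinders around it, becomes an element $g$ of a unipotent group. The projections that govern $\dim\mu$ become cosets $gL$.

For each subgroup $L$ we construct a limiting local measure, and obtain a dichotomy.

* If the local measure has a nontrivial stabilizer, some direction carries full entropy, and we enlarge $L$.
* Otherwise the local measure determines position along its leaf. A shearing argument then shows that $L$ is normal. After that, either $gL$ carries all the available entropy, or $L$ moves the point in every direction.

No inverse theorem for entropy is used.

Several ideas come from earlier work. Stabilizers of leafwise measures and shearing are tools of measure rigidity; see Ratner [Ra], Einsiedler and Katok [EK], and Lindenstrauss [Li]. A planar precursor of Proposition 3.3 is the result in [HR] that the direction of the cylinders is a function of the point when $\dim\mu<2$. Conditioning on contraction data appears in [GSSY]. The use of longer words to separate jets is from [R2]. The final passage from entropies to dimension is a variant of the argument of Ledrappier and Young [LY].

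Section 2 constructs the linear model, Section 3 proves the dichotomy, and Section 4 proves Theorem 1.3.

## 2. Preliminaries

### 2.1. Basic notations

Logarithms are natural. Write points of the Bernoulli shift $(\Lambda^{\mathbb Z},p^{\mathbb Z},\sigma)$ as $z=(\xi,\omega)$, where $\xi$ consists of the negative coordinates. Thus $\sigma z=(\xi\omega_0,\sigma\omega)$. Put $x=\Pi\omega$.

"With high probability" means with probability tending to $1$. A *copy of $z$ over* a $\sigma$-algebra $\mathcal G$ is a random point $\tilde z$ which, given $\mathcal G$, is independent of $z$ and has the same law. For a partition $\mathcal P$, put $\mathcal P_s=\sigma^{-s}\mathcal P$ and $\mathcal P_{[a,b)}=\bigvee_{a\le s<b}\mathcal P_s$.

We use two elementary facts.

**(P)** Let $Y$ be a random vector and $\eta>0$. There is a $\mathcal G$-measurable probability vector $Q(\cdot\mid y)$ on $\Lambda$, continuous in $y$ and bounded below by a positive constant, such that
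$$\mathbb E[-\log Q(\omega_0\mid Y)]\le H(\omega_0\mid\mathcal G,Y)+\eta.$$
We call $Q$ a *predictor*. It is obtained by approximating the conditional law of $\omega_0$. Conversely, the expected loss $-\log Q$ of any prediction bounds from above the conditional entropy given the data it uses.

**(L)** If $Y_n$ is discrete and $Q_n$ is a $\mathcal G_n$-measurable probability vector, then almost surely $Q_n(Y_n)\le n^2\,\mathbb P(Y_n\mid\mathcal G_n)$ for all large $n$. Indeed, the ratio $Q_n(Y_n)/\mathbb P(Y_n\mid\mathcal G_n)$ has expectation at most $1$.

### 2.2. The linear model

Choose a small convex complex neighbourhood $X'$ of $X$ on which $\|D\varphi_i\|\le\varrho<1$, and which every $\varphi_i$ maps into a compact subset of itself. Let $\mathcal H$ be the real Hilbert space of square integrable holomorphic functions on $X'$ that are real on $X$. The operators $f\mapsto f\circ\varphi_i$ are compact and injective, and all their products are uniformly bounded.

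The multiplicative ergodic theorem for compact operators [Ru, LL] gives numbers $\lambda_0<\lambda_1<\cdots\to\infty$ and, for every $j$, a measurable equivariant splitting
$$\mathcal H=F_0(z)\oplus\dots\oplus F_j(z)\oplus F_{>j}(z).$$
Each $F_i$ is finite dimensional, and on it the cocycle $f\mapsto f\circ\varphi_{\omega|_n}$ is invertible with the single exponent $-\lambda_i$. On $F_{>j}$ the cocycle has norm at most $e^{-\lambda_{j+1}n+o(n)}$. The space $F_{\le j}=F_0\oplus\dots\oplus F_j$ depends only on $\xi$.

**Lemma 2.1.** *The space $F_0$ consists of the constants, and the functions in $F_{>0}$ vanish at $x$. The map $f\mapsto df_x$ sends $F_j$ onto the Oseledets space of covectors with exponent $-\lambda_j$, understood as $0$ if there is none. In particular, every $\chi_i$ is one of the $\lambda_j$. Moreover, $\lambda_1=\chi_1$ and $\dim F_1=1$.*

*Proof.* Splitting products into long blocks and using uniform continuity gives $\sup_{X'}\|D\varphi_{\omega|_n}\|\le e^{-\chi_1n+o(n)}$. So a function vanishing to order $k$ at $x$ has exponent at most $-k\chi_1$. The maps $f\mapsto f(x)$ and $f\mapsto df_x$ are equivariant and onto, so they send Oseledets spaces onto Oseledets spaces. This proves the claims on $F_0$, $F_{>0}$ and $df_x$. It also shows that $f\mapsto df_x$ is injective on $F_j$ when $0<\lambda_j<2\chi_1$. Since $\chi_1$ is simple, the last claim follows. ∎

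Let $\pi_\xi\in F_{\le1}(\xi)$ be a unit vector orthogonal to the constants. Let $E(\omega)\subset T_x\mathbb R^d$ be the Oseledets line with the weakest contraction. It depends only on $\omega$, and $D\varphi_iE(\omega)=E(i\omega)$. A function $f$ has a nonzero $F_1(z)$-component exactly when $df_x(E(\omega))\ne0$.

Fix $J$ with $\lambda_J=\chi_d$. Take a measurable orthonormal basis of $F_{\le J}(\xi)$ adapted to the flag, and rescale its first element to be $1$. This defines an analytic map
$$\Theta_\xi:X\to V=V_0\oplus\dots\oplus V_J,\qquad V_0=\mathbb Re_0,\quad V_1=\mathbb Re_1.$$
We give $V_j$ the weight $\lambda_j$. We have $\Theta_\xi\circ\varphi_{\omega_0}=T\,\Theta_{\xi\omega_0}$ for a block lower triangular matrix $T=T(\xi,\omega_0)$.

Let $A$ be the block diagonal part of $T$. It lies in $G=\prod_{j=1}^JGL(V_j)$, which acts trivially on $V_0$. The cocycle $A$ is bounded and has the single exponent $-\lambda_j$ on $V_j$. Its determinant has a finite exponent, so $\log\|A^{-1}\|$ is integrable.

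Let $U$ be the block lower unipotent group. Its Lie algebra $\mathfrak u$ is positively graded, with $\operatorname{Hom}(V_k,V_j)$ of weight $\lambda_j-\lambda_k$. There is a unique $g=g(z)\in U$ such that the $V_j$-coordinates of $g^{-1}\Theta$ lie in $F_j(z)$ for every $j$. By equivariance and Lemma 2.1,
$$T\,g(\sigma z)=g(z)A,\qquad \Theta(x)=ge_0,\qquad d\Theta_x(E)=gV_1,\tag{2.1}$$
and $g^{-1}d\Theta_x(\mathbb R^d)$ is a graded subspace of $V$ with weights $\chi_1,\dots,\chi_d$.

### 2.3. Conditioning on the contraction

We next make $A$ known in advance, at a small cost in entropy. Let $\Delta\in G$ act on $V_j$ by $e^{-\lambda_j}$, and write $A^{(n)}=A(z)\cdots A(\sigma^{n-1}z)$.

**Lemma 2.2.** *For every $\varepsilon>0$ there are an ergodic invertible extension $(\Omega,\mathbb P,\sigma)$ of the Bernoulli shift, an invariant $\sigma$-algebra $\mathcal E$, and a $\sigma$-algebra $\mathcal F\supset\mathcal E\vee\sigma(\xi)$ with the following properties, after an $\mathcal F$-measurable change of basis in $G$.*

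1. *$A$ is $\mathcal E$-measurable, and $\log\|(\Delta^{-n}A^{(n)})^{\pm1}\|=o(n)$ almost surely.*
2. *For $n\ge0$, $\mathcal F^n:=\sigma^{-n}\mathcal F$ equals $\mathcal F\vee\sigma(\omega|_n)$. These $\sigma$-algebras generate all measurable sets.*
3. *$H(\omega_0\mid\mathcal F)\ge H(p)-\varepsilon$.*
4. *$H(\mathcal P_{[0,n)}\mid\omega|_n)=o(n)$ for every finite partition $\mathcal P$.*
5. *Let $W(z)$ be a measurable family of subspaces of a rational representation of $G$, with $A(z)W(\sigma z)\subset W(z)$ almost surely, or with the reverse inclusion. Then equality holds, $W$ is graded by the eigenspaces of $\Delta$, and $W$ is $\mathcal E$-measurable.*

*Proof.* We use the zero exponent case of Ruelle's inequality: a skew product with compact manifold fibres, whose $n$-step fibre maps have Lipschitz constants $e^{o(n)}$, has zero entropy relative to its base.

Put $\bar A=\Delta^{-1}A$. Take a cocompact lattice $\Gamma<G$ [Bo], a bounded fundamental domain for it, and a large integer $m$. On $\Omega=\Lambda^{\mathbb Z}\times\mathbb Z/m\times\Gamma\backslash G$, with the product of the Bernoulli and Haar measures, set
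$$\sigma(z,j,\Gamma y)=(\sigma z,\,j+1,\,\Gamma y\bar A(z)).$$
The state $(\xi,j,\Gamma y)$ is independent of $\omega$. Let $\mathcal A$ be the $\sigma$-algebra it generates. Invariant functions of a stationary Markov chain depend only on its present state, so this independence persists in ergodic components. We pass to one. Its entropy is $H(p)$ by Ruelle's inequality, and this gives (4).

When $j=0$, let $C$ be the representative of $\Gamma y$ in the fundamental domain. For the other values of $j$, define $C$ successively by $C\circ\sigma=C\bar A$. Then $C$ is $\mathcal A$-measurable and $\log\|C^{\pm1}\|$ is integrable. Replace $\Theta,g,A$ by $C\Theta$, $CgC^{-1}$ and $CA(C\circ\sigma)^{-1}$, and change $T$ accordingly.

The new $A$ equals $\Delta$, except once every $m$ steps, when it equals $\Delta\gamma$ with $\gamma\in\Gamma$. Here $\log\|\gamma^{\pm1}\|\le\log\|(\bar A^{(m)})^{\pm1}\|+O(1)$, which has expectation $o(m)$. Lattice points grow at most exponentially in this logarithmic norm, so $H(\gamma)=o(m)$. For large $m$, the factor generated by $j$ and the new $A$ therefore has entropy at most $\varepsilon$.

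Let $\mathcal E$ be the relative Pinsker $\sigma$-algebra over this factor, that is, the largest factor with zero entropy relative to it. Set $\mathcal F=\mathcal A\vee\mathcal E$. Then (1) and (2) hold.

For a finite $\mathcal E$-measurable partition $\mathcal Q$, stationarity gives
$$nH(\omega_0\mid\mathcal A,\mathcal Q)\ge H(\omega|_n\mid\mathcal A,\mathcal Q_{[0,n)})\ge nH(p)-H(\mathcal Q_{[0,n)}).$$
Divide by $n$, let $n\to\infty$, and let $\mathcal Q$ increase to $\mathcal E$. This proves (3).

In (5), $\dim W$ is monotone along orbits, hence constant. The eigenspaces of $\Delta$ are the Oseledets spaces, and an invariant subbundle splits along them. On the Grassmannian of each eigenspace the cocycle has Lipschitz constants $e^{o(n)}$. So the process $W\circ\sigma^n$ has zero relative entropy and is $\mathcal E$-measurable. ∎

From now on $z$ denotes a point of $\Omega$, unless we say otherwise. Let $c_n=c_n(z)$ be conjugation by $A^{(n)}$. It scales the weight $\lambda$ part of $\mathfrak u$ by $e^{-\lambda n+o(n)}$. By (2.1),
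$$g(z)=g_n\cdot c_n\big(g(\sigma^nz)\big),\qquad\text{where $g_n\in U$ is $\mathcal F^n$-measurable.}\tag{2.2}$$

### 2.4. Admissible subalgebras

An *admissible subalgebra* is an $\mathcal E$-measurable family $\mathfrak l(z)$ of graded subalgebras of $\mathfrak u$ with $c_1\mathfrak l(\sigma z)=\mathfrak l(z)$. The corresponding group is denoted by the capital letter. Put
$$q_{\mathfrak l}=gL,\qquad\mathcal F_{\mathfrak l}=\mathcal F\vee\sigma(q_{\mathfrak l}),\qquad H_{\mathfrak l}=H(\omega_0\mid\mathcal F_{\mathfrak l}),\qquad h_{\mathfrak l}=H(\omega_0\mid\mathcal F)-H_{\mathfrak l}.$$
By (2.2), $\sigma^{-n}\mathcal F_{\mathfrak l}=\mathcal F_{\mathfrak l}\vee\sigma(\omega|_n)$. The chain rule and the ergodic theorem give
$$H(\omega|_n\mid\mathcal F_{\mathfrak l})=nH_{\mathfrak l},\qquad-\log\mathbb P(\omega|_n\mid\mathcal F_{\mathfrak l})=nH_{\mathfrak l}+o(n)\quad\text{a.s.}\tag{2.3}$$
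For a graded space $W$, write $\chi(W)$ for the sum of its weights, counted with multiplicity.

**Lemma 2.3.**

1. *If $\Sigma(z)$ is a measurable family of closed subgroups of $U$ with $c_1\Sigma(\sigma z)=\Sigma(z)$, then $\Sigma$ is the group of an admissible subalgebra.*
2. *Let $\mathfrak l$ be admissible, and let $\tilde z$ be a copy of $z$ over $\mathcal F_{\mathfrak l}$. Given $z$, the Zariski closure of the law of $g(z)^{-1}g(\tilde z)$ is the group of an admissible subalgebra $\mathfrak l'\subset\mathfrak l$, and $\mathcal F_{\mathfrak l'}=\mathcal F_{\mathfrak l}$.*

*Proof.* (1) Let $r(z)\in(0,\infty]$ be the infimum of $\|\log y\|$ over the elements of $\Sigma(z)$ outside its identity component. Then $r(z)\le\|c_n\|\,r(\sigma^nz)$, so recurrence forces $r=\infty$. Thus $\Sigma$ is connected. Apply Lemma 2.2(5) to its Lie algebra.

(2) Consider the polynomials on $U$ of degree at most $k$ that vanish almost everywhere for this law. Conditioning on $\tilde\omega_0=\omega_0$ and using (2.2) shows that they form a family as in Lemma 2.2(5). So the Zariski closure $Z(z)$ is equivariant and $\mathcal E$-measurable. In particular $Z(\tilde z)=Z(z)$.

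On the other hand, $Z(\tilde z)=y^{-1}Z(z)$ for $y=g(z)^{-1}g(\tilde z)$. Thus the left stabilizer of $Z$ contains a Zariski dense subset of $Z$, and so contains $Z$. Since $Z$ contains the identity, it is a group, and (1) applies. Finally, $q_{\mathfrak l'}(\tilde z)=q_{\mathfrak l'}(z)$ almost surely, so $q_{\mathfrak l'}$ is $\mathcal F_{\mathfrak l}$-measurable. ∎

Call $\mathfrak l'$ the *hull* of $\mathfrak l$, and call $\mathfrak l$ *reduced* if it equals its hull. Hulls are reduced.

Let $\mathfrak n$ be the hull of $\mathfrak u$. The coset $gN$ is $\mathcal F$-measurable. After multiplying $\Theta$ and $g$ on the left by an $\mathcal F$-measurable element of $U$, we may assume that $g\in N$. This preserves (2.1), (2.2) and all the $\sigma$-algebras above. Now $g_n\in N$, and every reduced subalgebra lies in $\mathfrak n$.

### 2.5. Depth and prediction

An element $y\in U$ has *depth* $t$ if $\|(\log y)_\lambda\|\le e^{-\lambda t}$ for every weight $\lambda$. A coset has depth $t$ if one of its elements does.

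By (2.2) and stationarity, $g^{-1}g_t$ has depth $t-o(t)$ with high probability. The same holds for $g(z)^{-1}g(z')$ whenever $z'$ is a copy of $z$ over a $\sigma$-algebra containing $\mathcal F^t$.

**Lemma 2.4.** *Let $\mathfrak l$ be admissible, $\mathcal P$ a finite partition, and $0<a<b$. For each $t$ let $\hat g$ be a random element of $U$, possibly defined on an extension of $\Omega$. Suppose that $g^{-1}\hat gL$ has depth $bt$ with probability at least $1-\eta-o(1)$ as $t\to\infty$. Then, uniformly for $0\le s\le at$,*
$$H(\omega_s\mid\mathcal F^s,\mathcal P_s,\hat g)\le H(\omega_0\mid\mathcal F_{\mathfrak l},\mathcal P)+O(\sqrt\eta)+o(1).$$

*Proof.* The element
$$c_s^{-1}(g_s^{-1}\hat g)=g(\sigma^sz)\,c_s^{-1}(g^{-1}\hat g)$$
is determined by $\mathcal F^s$ and $\hat g$. On the stated event, its $L$-coset is exponentially close to $q_{\mathfrak l}(\sigma^sz)$ with high probability. Use it in a predictor (P) for $\omega_0$ given $\mathcal F\vee\mathcal P$ and $q_{\mathfrak l}$, shifted to time $s$. Revealing whether the event holds, and using the trivial bound on its complement, costs $O(\sqrt\eta)+o(1)$. ∎

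## 3. A dichotomy for admissible subalgebras

Let $\mathfrak l\subset\mathfrak n$ be admissible. Its normalizer $\mathfrak l^+$ in $\mathfrak n$ is admissible too. Let
$$\mathcal S_{\mathfrak l}=\bigcap_{n\ge0}\sigma^n\mathcal F_{\mathfrak l},$$
which is an invariant $\sigma$-algebra contained in $\mathcal F_{\mathfrak l}$. We call $\mathfrak l$ *rigid* if $\mathcal F_{\mathfrak l}=\mathcal F_{\mathfrak l^+}\vee\mathcal S_{\mathfrak l}$.

In the rigid case, for each $\eta>0$ there is a finite $\mathcal S_{\mathfrak l}$-measurable partition $\mathcal P$ with
$$H(\omega_0\mid\mathcal F_{\mathfrak l^+},\mathcal P)\le H_{\mathfrak l}+\eta.\tag{3.1}$$
A point and its copy over $\mathcal F_{\mathfrak l}$ lie in the same atom of $\mathcal P_s$ for *every* $s$. This is how rigidity will be used.

### 3.1. A direction of full entropy

**Proposition 3.1.** *If $\mathfrak l$ is not rigid, there is an admissible $\mathfrak b$ with $\mathfrak l\subsetneq\mathfrak b\subset\mathfrak l^+$ and $h_{\mathfrak l}-h_{\mathfrak b}\ge\chi(\mathfrak b/\mathfrak l)$.*

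*Proof.* Write $\mathcal S=\mathcal S_{\mathfrak l}$ and $q=q_{\mathfrak l}$. Among the admissible $\mathfrak b$ between $\mathfrak l$ and $\mathfrak l^+$ with $\mathcal F_{\mathfrak b}\vee\mathcal S\ne\mathcal F_{\mathfrak l}$, choose one of minimal dimension. Then $\mathfrak b\ne\mathfrak l$. The group $R=B/L$ acts on $N/L$ on the right, and its orbits are the fibres of $N/L\to N/B$. The map $c_n$ induces an isomorphism $R(\sigma^nz)\to R(z)$.

*Step 1: the local measure.* Put $z_n=\sigma^{-n}z$ and $c^n=c_n(z_n)$. For a copy $\tilde z$ of $z$ over $\sigma^n\mathcal F_{\mathfrak b}$, define $y\in R(z)$ by
$$q(\tilde z_n)=q(z_n)\,c^n(y).$$
Let $m_n^z$ be the law of $y$ given $z$. We claim that, almost surely, suitable multiples of $m^z_n$ converge vaguely to a nonzero Radon measure $S(z)$.

Take $Z\in R(z)$ which, given $\mathcal E$, is independent of $z$ and has a continuous positive density $\kappa$. The $\sigma$-algebras
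$$\mathcal G_n=\sigma^n\mathcal F\vee\sigma\big(q(z_n)c^n(Z)\big)$$
decrease, by (2.2). By Bayes' formula, the law of $Z$ given $\mathcal G_n$ is the image under $y\mapsto y^{-1}Z$ of the probability measure proportional to $\kappa(y^{-1}Z)\,dm_n^z(y)$. These laws converge weakly almost surely, by the reverse martingale theorem. Fix $Z$ using Fubini's theorem and divide by $\kappa(y^{-1}Z)$. This proves the claim.

We regard $S$ as defined up to a scalar. The definition gives three properties:

* $S$ is $\mathcal S$-measurable, since $m_n$ is $\sigma^n\mathcal F_{\mathfrak l}$-measurable.
* $c_1S(\sigma z)=S(z)$.
* If $z,\tilde z$ lie in the same atom of $\mathcal F_{\mathfrak b}$ and $q(\tilde z)=q(z)y$, then $S(\tilde z)=y^{-1}S(z)$.

*Step 2: $S$ is Haar measure.* By Lemma 2.3(1), the stabilizer of $S$ under left translations is $B'/L$ for an admissible $\mathfrak b'\subset\mathfrak b$. Let $\tilde z$ be a copy of $z$ over $\mathcal F_{\mathfrak b}\vee\mathcal S$. Then $S(\tilde z)=S(z)$, so the element $y$ above lies in $B'/L$. Hence $q_{\mathfrak b'}$ is measurable for $\mathcal F_{\mathfrak b}\vee\mathcal S$, and $\mathcal F_{\mathfrak b'}\vee\mathcal S=\mathcal F_{\mathfrak b}\vee\mathcal S$. Minimality gives $\mathfrak b'=\mathfrak b$.

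So translations multiply $S$ by a positive character of $R$. The logarithm of this character at $\sigma^nz$ is its logarithm at $z$ composed with $c_n$, which tends to $0$. By recurrence the character is trivial, and $S$ is Haar measure.

*Step 3: entropy.* Let $\mathcal O_z\subset R(z)$ be the union over $n\ge0$ of the $c_n$-images of the unit ball of $R(\sigma^nz)$, in exponential coordinates. This is a bounded neighbourhood of the identity with Haar null boundary, and $c_1\mathcal O_{\sigma z}\subset\mathcal O_z$. The nonnegative functions
$$f_j(z)=\log\frac{m_j^z(\mathcal O_z)}{m_j^z(c_1\mathcal O_{\sigma z})}$$
converge almost surely to the logarithm $f$ of the corresponding ratio of Haar measures. The Birkhoff sums of $f$ equal $n\chi(\mathfrak b/\mathfrak l)+o(n)$ in probability, so $\int f=\chi(\mathfrak b/\mathfrak l)$.

Put $\mathcal O_n=c_n\mathcal O_{\sigma^nz}$. Then
$$-\log m_0^z(\mathcal O_n)\ge\sum_{j<n}f_j(\sigma^jz).$$
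Truncating the $f_j$ and applying the ergodic theorem shows that, for every $\eta>0$, with high probability
$$m_0^z(\mathcal O_n)\le e^{-n(\chi(\mathfrak b/\mathfrak l)-\eta)}.\tag{3.2}$$

For a lower bound, let $u=\omega|_n$, let $\tilde z$ be a copy over $\mathcal F_{\mathfrak b}$, and write $q(\tilde z)=q(z)y$. Call $\tilde z$ *good* if its own first $n$ letters have conditional probability at most $e^{-n(H_{\mathfrak l}-\eta)}$ given $\mathcal F_{\mathfrak l}$. Given $z$, consider the event that $\tilde z$ is good, $\tilde\omega|_n=u$ and $y\in\mathcal O_n$.

Conditioning on $q(\tilde z)$ shows that this event has probability at most $e^{-n(H_{\mathfrak l}-\eta)}m_0^z(\mathcal O_n)$. Conditioning on $\tilde\omega|_n=u$ shows that it has probability at least
$$\mathbb P(u\mid\mathcal F_{\mathfrak b})\Big(m_0^{\sigma^nz}(\mathcal O_{\sigma^nz})-\mathbb P(\text{not good}\mid\mathcal F_{\mathfrak b},u)\Big).$$
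In the bracket, the first term is positive and its law does not depend on $n$. The second tends to $0$ in probability, by (2.3). Hence, with high probability,
$$m_0^z(\mathcal O_n)\ge e^{-n(H_{\mathfrak b}-H_{\mathfrak l}+2\eta)}.$$
Compare with (3.2) and let $\eta\to0$. ∎

### 3.2. A shearing lemma

**Lemma 3.2.** *Let $\mathfrak l$ be a graded subalgebra of $\mathfrak n$ which is not an ideal. There are $0<\theta<\theta_1<1$ and a proper graded ideal $\mathfrak m\subset\mathfrak n$, all determined by the graded pair $(\mathfrak n,\mathfrak l)$, with the following properties.*

1. *If $y\in L$ and $a\in N$ has depth $t$, then $yaL^+$ has depth $\theta_1t-O(1)$.*
2. *For each $\theta'>\theta$ there is $c>0$ such that the following holds for every Zariski dense sequence $y_1,y_2,\dots$ in $L$ and all sufficiently large $k$. If $a\in N$ has depth $t$ and $y_jaL$ has depth $\theta't$ for all $j\le k$, then $a\exp\mathfrak m$ has depth $(1+c)t-O(1)$.*

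*The implicit constants may depend on $y$ and the $y_j$, but not on $a$ or $t$.*

*Proof.* Write $\mathcal U$ for enveloping algebras, $|\cdot|$ for the weight of a homogeneous element, and $D\cdot Y$ for the adjoint action of $D\in\mathcal U(\mathfrak l)$ on $Y\in\mathfrak n$. Over homogeneous elements, set
$$\rho=\max\{|D|/|Y|:D\cdot Y\notin\mathfrak l\}>0,\qquad\theta=(1+\rho)^{-1}.$$
Let $\lambda$ be the least weight $|Y|$ of a pair attaining the maximum. Let $v$ and $v^+$ be the classes of $1$ in $\mathcal U(\mathfrak n)/\mathcal U(\mathfrak n)\mathfrak l$ and $\mathcal U(\mathfrak n)/\mathcal U(\mathfrak n)\mathfrak l^+$.

For homogeneous $Y_1,\dots,Y_k\in\mathfrak n$ of total weight $w$, we claim:

* (i) $DY_1\cdots Y_kv=0$ if $|D|>\rho w$;
* (ii) $DY_1\cdots Y_kv^+=0$ if $|D|=\rho w$ and $k\ge1$;
* (iii) $DY_1\cdots Y_kv=0$ if $|D|=\rho w$, $k\ge2$ and $w=\lambda$.

Claim (i) is clear for $k=0$. Suppose that $k\ge1$ and $|D|\ge\rho w$. The Leibniz rule writes $DY_1\cdots Y_kv$ as a sum of terms
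$$(D_1\cdot Y_1)\,D_2Y_2\cdots Y_kv,\qquad|D_1|+|D_2|=|D|.$$
By (i) for $k-1$, such a term vanishes if $D_1\cdot Y_1\in\mathfrak l$ or if $|D_2|>\rho(w-|Y_1|)$. In every other term we must have
$$|D_1|=\rho|Y_1|,\qquad|D_2|=\rho(w-|Y_1|),\qquad|Y_1|\ge\lambda.$$
This proves (i) and (iii). In those remaining terms, maximality of $\rho$ gives $D_1\cdot Y_1\in\mathfrak l^+$. This proves (ii) for $k=1$, and the general case follows by induction.

The two modules above are the spaces of point distributions at the base points of $N/L$ and $N/L^+$. Let $f$ be a homogeneous polynomial of weight $\nu>0$ on $N/L$. Taylor's formula expresses $f(yaL)$ as a finite combination of terms
$$\langle f,DY_1\cdots Y_kv\rangle,\qquad|D|+w=\nu.$$
Here $D$ is a homogeneous component of $y=e^{\log y}$ and the $Y_i$ are homogeneous components of $\log a$. Each term is $O(e^{-wt})$. By (i), only terms with $w\ge\theta\nu$ occur. On $N/L^+$, (i) and (ii) leave only terms with $w>\theta\nu$. Applying this to a finite system of homogeneous coordinates on $N/L^+$ proves (1).

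For (2), take $\nu=(1+\rho)\lambda$, and let $D(y)$ be the component of $y$ of weight $\rho\lambda$. By (i) and (iii), for some $c_0>0$,
$$f(yaL)=\langle f,D(y)(\log a)_\lambda v\rangle+O(e^{-(\lambda+c_0)t}).$$
For $y=y_j$ the left side is $O(e^{-\theta'\nu t})$, and $\theta'\nu>\lambda$. By Zariski density, the $D(y_j)$ with $j\le k$ span $\mathcal U(\mathfrak l)_{\rho\lambda}$ when $k$ is large. Thus, for some $c>0$ depending only on $\theta'$ and the weights, $(\log a)_\lambda$ is within $O(e^{-\lambda(1+c)t})$ of
$$\mathfrak k=\{Y\in\mathfrak n_\lambda:\mathcal U(\mathfrak l)_{\rho\lambda}Yv=0\}.$$
This subspace is proper by the choice of $\lambda$, and it contains $[\mathfrak n,\mathfrak n]_\lambda$ by (iii). Take $\mathfrak m=\mathfrak k\oplus\bigoplus_{\lambda'\ne\lambda}\mathfrak n_{\lambda'}$. ∎

### 3.3. Reduced rigid subalgebras are ideals

**Proposition 3.3.** *If $\mathfrak l$ is reduced and rigid, then it is an ideal of $\mathfrak n$.*

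*Proof.* Suppose not, and apply Lemma 3.2. By ergodicity its exponents are almost surely constant, and $\mathfrak m$ is admissible.

We have $h_{\mathfrak m}>0$. Otherwise, by (2.3), $q_{\mathfrak m}$ would be independent of $\omega$ given $\mathcal F$. It would then be $\mathcal F$-measurable, contradicting the definition of $\mathfrak n$.

Fix $\theta<\theta'<\theta_1$, and put $s_1=\lfloor\theta't\rfloor$. Let $\tilde z$ be a copy of $z$ over $\mathcal F_{\mathfrak l}$. We first show that
$$H(\tilde\omega|_{s_1}\mid\mathcal F,\omega|_t)\le s_1H_{\mathfrak l}+o(t).\tag{3.3}$$
We have $g(\tilde z)^{-1}g_t(z)=ya$, where $y=g(\tilde z)^{-1}g(z)\in L$ does not depend on $t$, and $a$ has depth $t-o(t)$ with high probability. By Lemma 3.2(1), $yaL^+$ has depth $\theta_1t-o(t)$ with high probability.

Take $\mathcal P$ as in (3.1). Apply Lemma 2.4 to $\tilde z$ and $\mathfrak l^+$, with $\hat g=g_t(z)$. Uniformly for $s<s_1$, this gives
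$$H(\tilde\omega_s\mid\mathcal F,\tilde\omega|_s,\mathcal P_s,\omega|_t)\le H_{\mathfrak l}+\eta+o(1).$$
The $\mathcal P$-names of $z$ and $\tilde z$ coincide, and $H(\mathcal P_{[0,s_1)}\mid\omega|_t)=o(t)$ by Lemma 2.2(4). Sum over $s$ and let $\eta\to0$ to obtain (3.3).

Now take copies $\tilde z^1,\dots,\tilde z^k$ of $z$ over $\mathcal F_{\mathfrak l}$, conditionally independent of each other. Put $W=(\tilde\omega^j|_{s_1})_{j\le k}$. By (2.3), $H(W\mid z)=ks_1H_{\mathfrak l}$. So for fixed $k$, (3.3) implies
$$I(\omega;W\mid\mathcal F^t)=o(t).\tag{3.4}$$
We contradict (3.4) by showing that $W$ helps to predict the letters after time $t$.

Let $(z',\tilde z'^1,\dots,\tilde z'^k)$ be a copy of the whole tuple over $\mathcal F^t\vee\sigma(W)$. Put $a=g(z)^{-1}g(z')$ and $y_j=g(\tilde z^j)^{-1}g(z)$. With high probability, $a$ has depth $t-o(t)$ and
$$y_jaL=g(\tilde z^j)^{-1}g(\tilde z'^j)L$$
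has depth $\theta't-o(t)$. Since $\mathfrak l$ is reduced, an infinite sequence of such $y_j$ is almost surely Zariski dense in $L$.

Given $\eta>0$, choose $k$ so that Lemma 3.2(2) applies with probability at least $1-\eta$. Then $a\exp\mathfrak m$ has depth $(1+c)t-o(t)$ with probability at least $1-\eta-o(1)$, and $c$ does not depend on $\eta$ or $k$.

The point $z'$ is conditionally independent of $z$ given $\mathcal F^t$ and $W$. Lemma 2.4 with $\hat g=g(z')$ therefore yields, for $t\le s<(1+c/2)t$,
$$H(\omega_s\mid\mathcal F^s,W)\le H_{\mathfrak m}+O(\sqrt\eta)+o(1).$$
But $H(\omega_s\mid\mathcal F^s)=H_{\mathfrak m}+h_{\mathfrak m}$. For small $\eta$ it follows that $I(\omega;W\mid\mathcal F^t)\ge ch_{\mathfrak m}t/4$ for large $t$. This contradicts (3.4). ∎

## 4. Proof of the main result

Set $h_*=h_{RW}$ if $\Phi$ is exponentially separated, and $h_*=h_F$ otherwise. We prove that the upper local dimension of $\mu$ is almost everywhere at most $\dim_L(h_F)$, and that the lower local dimension is almost everywhere at least $\dim_L(h_*)$. Since $h_F\le h_*$, this gives Theorem 1.3.

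### 4.1. Consequences of irreducibility

**Lemma 4.1.**

1. *No nonzero analytic function on $X$ vanishes $\mu$-almost everywhere.*
2. *No nonzero analytic $1$-form annihilates $E(\omega)$ at $\Pi\omega$ for almost every $\omega$.*
3. *For independent $\xi^1,\dots,\xi^r$, the probability that the forms $d\pi_{\xi^i}$ span the cotangent space at every point of $K$ tends to $1$ as $r\to\infty$.*

*Proof.* If a form had the property in (2), so would all its pullbacks. They could then not span at a typical point. Applying (2) to $f\,dx_1$ gives (1).

For (3), consider the support of the law of the line $\mathbb R\pi_\xi$, modulo constants. It is preserved by pullbacks, because $\pi_\xi\circ\varphi_i$ is proportional to $\pi_{\xi i}$ modulo constants. By irreducibility, the differentials of its members span at each point of $K$. By compactness, finitely many members suffice for all of $K$, and this is an open condition on those members. ∎

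**Lemma 4.2.** *If $\varepsilon$ in Lemma 2.2 is small enough, the following holds. Let $\mathfrak l$ be an admissible ideal of $\mathfrak n$ with $e_1\in\mathfrak le_0$. Then the weights of $\mathfrak le_0$ include $\chi_1,\dots,\chi_d$, with multiplicity.*

*Proof.* Let $\mathcal W_\xi$ be the finite dimensional space spanned by the forms $f_1\cdots f_{\dim V}\,df$, with $f,f_i\in F_{\le J}(\xi)$. By Lemma 4.1(2), there are finitely many points in the support of the law of $(x,E)$ at which no nonzero member of $\mathcal W_\xi$ vanishes simultaneously. This is an open condition on the points.

Using a countable base, we obtain open sets $\mathcal O_1,\dots,\mathcal O_r$ of pairs (point, line), each of positive probability, with the following property for a positive measure set of $\xi$: no nonzero member of $\mathcal W_\xi$ has a zero in every $\mathcal O_j$.

By Lemma 2.2(3), $I(\omega|_n;\mathcal F)\le\varepsilon n$ for every $n$. Pinsker's inequality and approximation by cylinder sets show that $\mathbb P((x,E)\in\mathcal O_j\mid\mathcal F)$ converges in probability to $\mathbb P((x,E)\in\mathcal O_j)$ as $\varepsilon\to0$. So for small $\varepsilon$ there is an event in $\mathcal F$, of positive probability, on which no nonzero member of $\mathcal W_\xi$ annihilates $E$ conditionally almost surely.

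Put $k=\dim\mathfrak le_0$. Since $g\in N$ normalizes $\mathfrak l$, the space $\mathfrak l\Theta(x)=g\,\mathfrak le_0$ has dimension $k$. It contains $d\Theta_x(E)$, by (2.1). Choose $Y_1,\dots,Y_k$ from an $\mathcal E$-measurable basis of $\mathfrak l$. The components of
$$Y_1\Theta\wedge\dots\wedge Y_k\Theta\wedge d\Theta$$
are $\mathcal F$-measurable members of $\mathcal W_\xi$ that annihilate $E$ almost surely. On the event just found, they vanish identically.

There we obtain $g^{-1}d\Theta_x(\mathbb R^d)\subset\mathfrak le_0$, and the left side has weights $\chi_1,\dots,\chi_d$. The weights of $\mathfrak le_0$ are almost surely constant, so the lemma follows. ∎

### 4.2. Entropy of the slowest coordinate

This subsection concerns only the original Bernoulli shift. Let $[y]_s$ be the dyadic cube of level $\lceil s\rceil$ containing $y$, and set
$$e_n(s)=H\big([\pi_\xi(\Pi\omega)]_s\mid\xi,\sigma^n\omega\big).$$
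This is nondecreasing in $s$ and is at most $n\log|\Lambda|$.

**Proposition 4.3.** *For every $\delta>0$ there is $M$ such that $\limsup_ne_n(Mn)/n\ge h_*-\delta$.*

*Proof.* Let $\ell$ be a fixed integer multiple of $n$. Take independent Bernoulli words $u\in\Lambda^n$ and $w,w'\in\Lambda^\ell$, and independent sequences $\xi^i,\omega^k$ with $1\le i,k\le r$. Let $\mathcal Z$ be generated by all of these except $u$. Put
$$y_k=\varphi_u\varphi_w\Pi\omega^k,\qquad O_{ik}=\pi_{\xi^iw'}(y_k).$$
Then $H([O_{ik}]_s\mid\mathcal Z)=e_n(s)$ for all $i,k$. We show that the numbers $O_{ik}$ agree at a coarse scale, while at a fine scale they jointly carry entropy about $nh_*$. The constants $a,b,r$ below do not depend on $\ell/n$.

*Step 1: the coarse scale.* Decompose $\pi_{\xi^i}$ along the Oseledets splitting at $(\xi^1,w'\omega^1)$. Its $F_1$-component is almost surely nonzero, because $d\pi_{\xi^i}(E(w'\omega^1))\ne0$. The law of its size does not depend on $\ell$. Compose with $\varphi_{w'}$ and use $\lambda_1<\lambda_2$. With high probability, $\pi_{\xi^iw'}$ is exponentially close in $\ell$ to $\pm\pi_{\xi^1w'}$. Also $|y_k-y_1|=O(\varrho^\ell)$. So there is $a>0$ such that
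$$H\big([O_{ik}]_{a\ell}\mid[O_{11}]_{a\ell},\mathcal Z\big)=o(n).\tag{4.1}$$

*Step 2: recovering the points $y_k$.* Choose $r$ so large that the event in Lemma 4.1(3) has probability at least $1-\delta$. On that event and for large $\ell$, the map $(\pi_{\xi^i})_{i\le r}$ is bi-Lipschitz on the small set $\varphi_{w'}(X)$, with a constant independent of $\ell$ and $w'$.

Up to an additive constant, $\pi_{\xi^i}\circ\varphi_{w'}$ is a bounded multiple of $\pi_{\xi^iw'}$. Also $\varphi_{w'}^{-1}$ is $C^\ell$-Lipschitz. After enlarging $C$, with probability at least $1-\delta-o(1)$,
$$\max_i|\pi_{\xi^iw'}(y)-\pi_{\xi^iw'}(y')|\ge C^{-\ell}|y-y'|\qquad\text{for all }y,y'\in X.\tag{4.2}$$

*Step 3: the fine scale.* We find $b$ and a function $W$ of $u$ and $\mathcal Z$ with two properties. First, $H(W\mid\mathcal Z)\ge nh_*-o(n)$. Second, on a $\mathcal Z$-measurable event of probability at least $1-2\delta-o(1)$, the cubes $[O_{ik}]_{b\ell}$ determine $W$ up to $O(1)$ possibilities.

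Suppose first that $h_*=h_F$. Take $W=[y_1]_{b_0n}$ with $b_0$ a large constant. Then $W$ and the first $s<n$ letters of $u$ determine $\Pi\sigma^s(uw\omega^1)$ up to an exponentially small error. By (P), $I(u;W)\ge nh_F-o(n)$. Since $u$ is independent of $\mathcal Z$, we have $H(W\mid\mathcal Z)\ge I(u;W)$. The second property follows from (4.2).

Suppose next that $\Phi$ is exponentially separated. Take $W=\varphi_u$, so that $H(W\mid\mathcal Z)\ge nh_{RW}$. Restrict to $n=\lfloor n'/2\rfloor$, where $n'$ is a length at which separation holds.

Let $f=\varphi_v-\varphi_{v'}\ne0$ with $v,v'\in\Lambda^n$. Append any word of length $n'-n$ to both $v$ and $v'$. The resulting maps are distinct by analyticity. So $|f|\ge c^{n'}$ somewhere within distance $O(\varrho^n)$ of any given point of $K$. By Taylor's theorem there is an order $\kappa$, depending only on $c$ and $\varrho$, such that for large $n$ the $\kappa$-jet of $f$ has norm at least $c^{3n}$ at every point of $K$. Pullback by $\varphi_w$ shrinks $\kappa$-jets by at most an exponential factor. Hence some component of $f$, again denoted by $f$, satisfies
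$$\|f\|=O(1),\qquad\|f\circ\varphi_w\|\ge e^{-b_1\ell},$$
where $b_1$ depends only on $\Phi$ and $c$.

Choose $j$ with $\lambda_{j+1}>b_1+2$. Use the Oseledets splitting at $(\xi^0,w\omega^0)$, where $\xi^0,\omega^0$ are further independent sequences. With high probability, simultaneously for all such $f$, the function $f\circ\varphi_w$ is within $e^{-(b_1+2)\ell}$ of $F_{\le j}(\xi^0w)$.

By Lemma 4.1(1), we may increase $r$ so that evaluation at $\Pi\omega^1,\dots,\Pi\omega^r$ is injective on this space with probability at least $1-\delta$. The law of the norm of the inverse does not depend on $\ell$. So with probability at least $1-\delta-o(1)$,
$$\max_k|f(\varphi_w\Pi\omega^k)|\ge e^{-(b_1+1)\ell}\qquad\text{for all such }f.$$
Together with (4.2), this gives the second property.

*Step 4: pigeonholing.* Enlarge $b$ so that $b/a$ is an integer greater than $1$. Step 3 and (4.1) give
$$nh_*\le e_n(a\ell)+r^2\big(e_n(b\ell)-e_n(a\ell)\big)+2\delta n\log|\Lambda|+o(n).$$
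Apply this with $\ell=(b/a)^jn$ for $0\le j<j_0$. The corresponding intervals $[a\ell,b\ell]$ are adjacent, so for one of them the increment of $e_n$ is at most $n\log|\Lambda|/j_0$. Take $j_0>r^2/\delta$ and $M=a(b/a)^{j_0}$. Then
$$\limsup_ne_n(Mn)/n\ge h_*-3\delta\log|\Lambda|.$$
Starting from a smaller $\delta$ proves the proposition. ∎

### 4.3. Entropies of the projections

For $1\le k\le J$, let
$$\mathfrak l_k=\{Y\in\mathfrak u:Ye_0\in V_{>k}\}.$$
This subalgebra is admissible. The coset $q_{\mathfrak l_k}$ carries the same information as $\Theta^{\le k}(x)$, the part of $\Theta(x)$ in $V_0\oplus\dots\oplus V_k$.

**Proposition 4.4.** *Let $\delta>0$. If $\varepsilon$ is small enough, then for all $1\le k\le J$,*
$$h_{\mathfrak l_k}\ge\min\Big\{h_*-2\delta,\ \sum_{\chi_i\le\lambda_k}\chi_i\Big\}.$$

*Proof.* Take $M$ from Proposition 4.3, and an integer $M'\ge2$ with $\varrho^{M'}\le2^{-M}$. Choose $\varepsilon<\delta/M'$ small enough for Lemma 4.2.

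For admissible $\mathfrak l$, let $w(\mathfrak l)$ be the sum of the weights of the image of $\mathfrak le_0$ in $V/V_{>k}$. Consider the reduced subalgebras satisfying
$$h_{\mathfrak l}+w(\mathfrak l)\le h_{\mathfrak l_k}.\tag{4.3}$$
The hull of $\mathfrak l_k$ is one of them. If such an $\mathfrak l$ is not rigid, take $\mathfrak b$ from Proposition 3.1. Since $w(\mathfrak b)-w(\mathfrak l)\le\chi(\mathfrak b/\mathfrak l)$, the hull of $\mathfrak b$ again satisfies (4.3). This step lowers $h_{\mathfrak l}$ by at least the smallest weight of $\mathfrak u$, so it can occur only finitely often.

We thus find a reduced rigid $\mathfrak l$ satisfying (4.3). By Proposition 3.3, it is an ideal of $\mathfrak n$. The event $e_1\in\mathfrak le_0$ is invariant, so there are two cases.

*Case 1: $e_1\in\mathfrak le_0$.* Lemma 4.2 gives $w(\mathfrak l)\ge\sum_{\chi_i\le\lambda_k}\chi_i$, and (4.3) finishes the proof.

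*Case 2: $e_1\notin\mathfrak le_0$.* Since $\mathfrak l$ is graded, the $V_1$-coordinate of $ge_0$ is then constant on $L$-cosets. So $\pi_\xi(x)$ is $\mathcal F_{\mathfrak l}$-measurable. Put
$$n'=M'n,\qquad\tau=\omega_n\dots\omega_{n'-1},\qquad O=[\pi_\xi(x)]_{Mn}.$$
The pair $(\xi,\omega|_{n'})$ determines $O$ up to $O(1)$ possibilities. By Lemma 2.2(3),
$$H(O\mid\mathcal F,\tau)\ge H(O\mid\xi,\tau)-I(\omega|_{n'};\mathcal F\mid\xi)-O(1)\ge e_n(Mn)-\varepsilon n'-O(1).\tag{4.4}$$

Let $\tilde z$ be a copy of $z$ over $\mathcal F_{\mathfrak l}$. It gives the same value of $O$, so $(\xi,\tilde\omega|_{n'})$ also determines $O$ up to $O(1)$ possibilities. Since $H(\tilde\omega|_{n'}\mid z)=n'H_{\mathfrak l}$,
$$H(O\mid\mathcal F,\tau)\le H(\tilde\omega|_{n'}\mid\mathcal F,\tau)-n'H_{\mathfrak l}+O(1).\tag{4.5}$$

Now $\mathfrak l^+=\mathfrak n$, so $\mathcal F_{\mathfrak l^+}=\mathcal F$. Take $\mathcal P$ as in (3.1). The $\mathcal P$-names of $z$ and $\tilde z$ agree, and $H(\mathcal P_{[n,n')}\mid\tau)=o(n)$ by Lemma 2.2(4). Use the trivial bound for the first $n$ letters of $\tilde\omega$ and (3.1) for the others. This gives
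$$H(\tilde\omega|_{n'}\mid\mathcal F,\tau)\le nH(\omega_0\mid\mathcal F)+(n'-n)(H_{\mathfrak l}+\eta)+o(n).$$
Combining this with (4.4) and (4.5),
$$e_n(Mn)\le nh_{\mathfrak l}+(\varepsilon+\eta)M'n+o(n).$$
Apply Proposition 4.3 and let $\eta\to0$. We get $h_{\mathfrak l}\ge h_*-2\delta$, and (4.3) again finishes the proof. ∎

### 4.4. Proof of Theorem 1.3

Let $I_n$ be the cube containing $x$ in the standard grid of side $e^{-n}$. The lower and upper limits of $-\frac1n\log\mu(I_n)$ are almost everywhere the lower and upper local dimensions of $\mu$.

*The lower bound.* Fix $\delta$ and $\varepsilon$ as in Proposition 4.4, and let $\eta>0$. For each $k$, choose a predictor $Q_k$ for $\omega_0$ given $\mathcal F$ and $\Theta^{\le k}(x)$, with expected loss at most $H_{\mathfrak l_k}+\eta$. Put
$$t_k=\lfloor(1-\eta)n/\lambda_k\rfloor\quad(1\le k\le J),\qquad t_{J+1}=0,\qquad u=\omega|_{t_1}.$$
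Choose a point $y\in X\cap I_n$ depending only on the cube. With $T^{(s)}=g_sA^{(s)}$, the vector $v_s=(T^{(s)})^{-1}\Theta(y)$ is determined by $\mathcal F$, $I_n$ and $\omega|_s$. It differs from $\Theta_{\sigma^sz}(\Pi\sigma^s\omega)$ by
$$g(\sigma^sz)\,(A^{(s)})^{-1}g(z)^{-1}\big(\Theta(y)-\Theta(x)\big).$$
For $s<t_k$ and large $n$, the part of this difference in $V_0\oplus\dots\oplus V_k$ has norm at most $\|g(\sigma^sz)\|e^{-\eta n/2}$.

For $t_{k+1}\le s<t_k$, predict the letter at time $s$ by $Q_k$, shifted to time $s$ and evaluated at $v_s^{\le k}$. The product of these predictions is a probability vector $Q$ on $\Lambda^{t_1}$ that depends only on $\mathcal F$ and $I_n$.

Consider the largest loss of $Q_k$ over perturbations of its argument of size at most $\eta'\|g(z)\|$. This is a bounded function of $z$, and it converges to the unperturbed loss as $\eta'\to0$. The ergodic theorem applied to it gives, almost surely,
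$$-\log Q(u)\le\sum_k(t_k-t_{k+1})(H_{\mathfrak l_k}+2\eta)+o(n).$$
By two applications of (L), for large $n$,
$$\mu(I_n)\le n^2\,\mathbb P(I_n\mid\mathcal F)\le n^2\frac{\mathbb P(u\mid\mathcal F)}{\mathbb P(u\mid I_n,\mathcal F)}\le n^4\frac{\mathbb P(u\mid\mathcal F)}{Q(u)}.$$
Use (2.3) with $\mathfrak l=\mathfrak u$, and let $\eta\to0$. Reading $1/\lambda_{J+1}$ as $0$, we obtain
$$\liminf_n-\frac1n\log\mu(I_n)\ge\sum_{k=1}^J\Big(\frac1{\lambda_k}-\frac1{\lambda_{k+1}}\Big)h_{\mathfrak l_k}.$$
Every $\chi_i$ is one of the $\lambda_k$. So Proposition 4.4 and the integral formula in (1.1) bound the right side below by $\dim_L(h_*)-2\delta/\chi_1$. The left side depends only on $x$, so we may let $\delta\to0$.

*The upper bound.* Fix $0\le j<d$, and put $t=\lfloor n/\chi_{j+1}\rfloor$ and $u=\omega|_t$. Almost surely, $\varphi_u(K)$ meets at most
$$\exp\Big(\sum_{i\le j}(n-\chi_it)+o(n)\Big)$$
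grid cubes. This is the standard covering estimate, as in [FS]. For a word $v$ of fixed length, the image under $\varphi_v$ of a small ball of radius $r$ is covered by $O_d(\alpha_1\cdots\alpha_j/\alpha_{j+1}^j)$ balls of radius $\alpha_{j+1}r$, where the $\alpha_i$ are the singular values of $D\varphi_v$ there. Apply this successively to the blocks of $u$, use the ergodic theorem, and let the block length tend to infinity.

By (L), almost surely for large $n$,
$$\mathbb P(I_n\mid u)\ge\exp\Big(-\sum_{i\le j}(n-\chi_it)-o(n)\Big),\qquad\mathbb P(u\mid I_n)\le n^2\,\mathbb P(u\mid x).$$
The ergodic theorem gives $\mathbb P(u)/\mathbb P(u\mid x)=e^{-th_F+o(n)}$. Since $\mu(I_n)=\mathbb P(u)\,\mathbb P(I_n\mid u)/\mathbb P(u\mid I_n)$, we get
$$\limsup_n-\frac1n\log\mu(I_n)\le j+\frac{h_F-\chi_1-\dots-\chi_j}{\chi_{j+1}}.$$
Minimizing over $j$ and using the trivial bound $d$ gives $\dim_L(h_F)$. This completes the proof of Theorem 1.3. ∎
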